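\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\rst}{{\restriction}}
\newcommand{\rca}{\mathsf{RCA}_0}
\newcommand{\aca}{\mathsf{ACA}_0}
\newcommand{\atr}{\mathsf{ATR}_0}
\newcommand{\tlpp}{\mathsf{TLPP}_0}
\newcommand{\pica}{\Pi^1_1\mbox{-}\mathsf{CA}_0}
\newcommand{\pio}{\Pi^1_1\mbox{-}\mathsf{CA}_0^{\Omega}}
\newcommand{\pig}{\Pi^1_1\mbox{-}\mathsf{CA}_0^{\Gamma}}
\newcommand{\Inf}{[\omega]^{\omega}}
\newcommand{\Fin}{[\omega]^{<\omega}}
\newcommand{\lex}{<_{\mathrm{lex}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\KB}{KB}

\title[From Generalized Higman's Theorem to Fra\"iss\'e's conjecture]{From Generalized Higman's Theorem to Fra\"iss\'e's conjecture: exact logical strength}
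\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pakhomov and Sold\`a proved in $\atr$ that the finite sequences, and hence the countable well-ordered sequences, over a better quasi-order (bqo) form a bqo. We extend their analysis to all countable scattered linear orders and find the exact axioms required. The extended statement, which is Laver's Theorem, is equivalent to Fra\"iss\'e's conjecture, and both are equivalent to a set existence principle that lies strictly between Towsner's $\tlpp$ and Freund's $\pig$. In particular, Fra\"iss\'e's conjecture is not provable in $\atr$.

Our main tool is a convergence lemma for functions evaluated along the tails of an infinite set. It also sharpens the result of Pakhomov and Sold\`a: the single instance of the Generalized Higman's Theorem for two letters implies $\atr$, and so does the statement that the three-element antichain is a bqo. Finally, we show that the preservation of bqos by labelled well-founded trees is equivalent to $\pica$.
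\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine the logical strength of the statement ``if $Q$ is a bqo, then the countable scattered linear orders labelled by $Q$ form a bqo under embeddability'', which we call Laver's Theorem \cite{laver}. Its restriction to finite orders is the Generalized Higman's Theorem, and its restriction to well-orders is Nash-Williams' Theorem \cite{nw}. For a one-element $Q$ it yields Fra\"iss\'e's conjecture, which says that the countable linear orders are well quasi-ordered by embeddability. The two restrictions were proved in $\pica$ by Marcone \cite{marcone-nwt}, then in $\tlpp$ by Towsner \cite{towsner}, and recently in $\atr$ by Pakhomov and Sold\`a \cite{ps}.

Whether $\atr$ also suffices for scattered orders has been open for a long time, even without labels. Shore \cite{shore} showed that Fra\"iss\'e's conjecture implies $\atr$ (see \cite{freund-manca} for a correction). Montalb\'an \cite{montalban-fra} proved it in $\pica$, by deriving it from the statement that the three-element antichain $\bar3$ is a $\Delta^0_2$-bqo. Freund \cite{freund-I} lowered the upper bound to a theory $\pig$ in the hierarchy of Suzuki and Yokoyama \cite{sy}, and Freund, Kowalik and Manca \cite{fkm} characterized that theory by a well-ordering principle. As far as we know, $\atr$ and $\pig$ were the best available bounds.

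We prove three sets of equivalences, the first two over $\rca$ and the third over $\atr$.
\begin{enumerate}
\item The Generalized Higman's Theorem, its instance for two letters, and the statement that $\bar3$ is a bqo are each equivalent to $\atr$ (Theorem \ref{thm:atr}).
\item Laver's Theorem, Fra\"iss\'e's conjecture, and the statement that $\bar3$ is a $\Delta^0_2$-bqo are each equivalent to a theory $\pio$ (Theorem \ref{thm:main}). This theory is strictly stronger than $\tlpp$ and strictly weaker than $\pig$ (Corollary \ref{cor:strict}).
\item The statement that labelled well-founded trees preserve bqos, and the statement that every bqo is a $\Delta^0_2$-bqo, are each equivalent to $\pica$ (Theorem \ref{thm:pica}).
\end{enumerate}
The second item is our main result. Roughly, $\pio$ says that for every set $A$ and well-order $\alpha$ there is an $\omega$-model in which the hyperjump of $A$ exists and the Turing jump can be iterated $\omega_1^A\cdot\alpha$ times. In the first item, the upper bound is the theorem of \cite{ps}, and what we add is the reversal. The reversal cited in \cite{ps} is Shore's, which concerns transfinite sequences. For the statement that $\bar3$ is a bqo, the best lower bound was $\aca^+$, due to Freund \cite{freund-3}. Our result answers \cite[Question 3.3]{marcone-survey} and \cite[Question 25]{montalban-open}.

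All the reversals start from the same fact, proved in Section \ref{sec:shift}. If $\bar3$ is a bqo, then every continuous $\Psi\colon\Inf\to2^\omega$ converges along the tails of some set $X$, at a rate that does not depend on $\Psi$. Since the rate is known in advance, the definition of $\Psi$ can refer to the limit of $\Psi$, and this lets us build jump hierarchies. The colouring used in the proof is a standard one from Borel combinatorics \cite{kst}. We were also guided by the finite colourings of non-dominating parts of the shift graph found by Di Prisco and Todorcevic \cite{dpt}, and by the fact that sufficiently sparse sets compute any given hyperarithmetical set (see \cite{solovay}).

In Section \ref{sec:hj} we apply the same construction to a $\Delta^0_2$ guess at the hyperjump, and we prove a matching upper bound. In Section \ref{sec:trees} we show that Fra\"iss\'e's conjecture makes $\bar3$ a $\Delta^0_2$-bqo, which is the converse of Montalb\'an's implication. In Section \ref{sec:laver} we obtain Laver's Theorem by combining Montalb\'an's method with the theorem of \cite{ps}, and we conclude the proof of the main result. Section \ref{sec:pica}, on which the main result does not depend, deals with trees labelled by an arbitrary bqo.

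We argue directly in second-order arithmetic, for which we refer to \cite{simpson}. The theory in which a statement is proved is given in parentheses.

\section{Basic definitions}\label{sec:def}

Quasi-orders (qos) and linear orders have domain contained in $\omega$. We write $\bar k$ for the antichain with $k$ elements, $P\sqcup Q$ for the disjoint union with no comparabilities between the two parts, and $\Lambda\cdot\alpha$ for the sum of $\alpha$ copies of $\Lambda$. The Kleene--Brouwer order of a tree $T$ is $\KB(T)$, and $\sqsubset$ denotes proper initial segments. We use a polynomial pairing function, and the code of a tuple or sequence is at least as large as its entries. A computation of fewer than $n$ steps queries and outputs only numbers below $n$.

Elements of $\Inf$ and $\Fin$ are identified with their increasing enumerations. We write $X^{-i}$ for $X$ without its $i$ least elements, and $X^-$ for $X^{-1}$. Elements of $2^\omega$ are also regarded as sets.

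\begin{Definition}
($\aca$) A total map $F$ from $\Inf$ to $\omega$ or to $\omega^\omega$ is \emph{continuous}, or $\Delta^0_1$, if for some set $A$ a single Turing functional computes $F(X)$ from $A\oplus X$ for all $X$. It is $\Delta^0_2$ if the same holds with $(A\oplus X)'$ in place of $A\oplus X$.

A map $F\colon\Inf\to Q$ is \emph{bad} if $F(X)\not\le_QF(X^-)$ for all $X$. For $\Delta\in\{\Delta^0_1,\Delta^0_2\}$, the qo $Q$ is a \emph{$\Delta$-bqo} if there is no bad $\Delta$-map into $Q$. A \emph{bqo} is a $\Delta^0_1$-bqo.
\end{Definition}

Throughout, $\Delta$ stands for one of these two classes. Any total map that is computed from the values of a $\Delta$-map at $X,X^-,X^{-2},\dots$ is again a $\Delta$-map. The $\Delta^0_2$-maps into $\omega$ are those of the form $F(X)=\lim_nf(X\rst n)$, where $f\colon\Fin\to\omega$ is eventually constant along every $X$ \cite[Lemma 3.1]{montalban-fra}.

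Over $\aca$ our definition of bqo agrees with the one by barriers \cite{cms}. Over $\rca$ we use barriers, and we take $\Delta^0_2$-maps to be given by $\Sigma^0_2$ graphs. With these conventions, each of ``$\bar3$ is a bqo'' and ``$\bar3$ is a $\Delta^0_2$-bqo'' implies $\aca$ over $\rca$ \cite[Section 2]{freund-3}.

The theory $\atr$ proves the open Ramsey theorem: for every open $O\subseteq\Inf$ there is an infinite $H$ such that $[H]^\omega$ is contained in $O$ or disjoint from $O$ \cite[Section V.9]{simpson}. Consequently it proves that finite qos, and disjoint unions of two bqos, are bqos. We identify $[H]^\omega$ with $\Inf$ through the enumeration of $H$, which commutes with $X\mapsto X^-$.

\begin{Definition}
($\rca$) An \emph{embedding} of $Q$-labelled linear orders is a strictly increasing map that sends each point to a point with a $\le_Q$-larger or equal label. We denote by $\Tr(Q)$ the class of non-empty well-founded trees whose nodes are labelled by $Q$. For $S,T\in\Tr(Q)$ we put $S\le T$ if there is a \emph{homomorphism} from $S$ to $T$, that is, a map which preserves $\sqsubset$ and satisfies the same condition on labels.
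\end{Definition}

A class of such structures is a wqo if every sequence $(C_n)$ in it has $n<m$ with $C_n\le C_m$. It is a bqo if for every such sequence and every continuous $F\colon\Inf\to\omega$ there is $X$ with $C_{F(X)}\le C_{F(X^-)}$.

We take the jump $Z'$ to be the set of pairs $\langle e,t\rangle$ such that machine $e$ with oracle $Z$ halts on input $t$. For a linear order $\Lambda$ and a set $Y$, let
\[
Y_\beta=\{p:\langle\beta,p\rangle\in Y\},\qquad Y_{<\beta}=\{\langle\gamma,p\rangle\in Y:\gamma<_\Lambda\beta\}.
\]
Then $Y$ is a \emph{jump hierarchy along $\Lambda$ over $Z$} if $Y_\beta=(Z\oplus Y_{<\beta})'$ for all $\beta\in\Lambda$. We use two standard consequences of effective transfinite recursion, provable in $\aca$ for a well-order $\Lambda$ computable from $Z$ (see \cite[Section VIII.3]{simpson}). First, a jump hierarchy along $\Lambda$ over $Z$ yields one over any set computable from $Z$. Second, a jump hierarchy along $\omega\cdot\Lambda$ over $Z$ yields a solution to any arithmetical recursion along $\Lambda$ with parameters computable from $Z$. In particular, $\atr$ amounts to the existence of jump hierarchies along all well-orders over all sets.

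\section{Convergence along the shift}\label{sec:shift}

The hypothesis on $\bar3$ enters our reversals only through the following Lemma.

\begin{Lemma}\label{lem:mono}
($\aca$) Suppose that $\bar3$ is a $\Delta$-bqo. For every $\Delta$-map $g\colon\Inf\to\omega$ there is $X$ such that $g(X^{-i})\le g(X^{-(i+1)})$ for all $i$.
\end{Lemma}
\begin{proof}
Suppose not. Call $X$ \emph{marked} if $g(X)>g(X^-)\le g(X^{-2})$. For every $X$, the sequence $g(X^{-i})$ has a descent, and a run of consecutive descents must end. So there is a least $d(X)$ such that $X^{-d(X)}$ is marked. If $d(X)=0$ then $d(X^-)>0$, and if $d(X)>0$ then $d(X^-)=d(X)-1$. Give $X$ the colour $2$ if $d(X)=0$, and the colour $d(X)\bmod2$ otherwise. This is a bad $\Delta$-map into $\bar3$.
\end{proof}

\begin{Definition}
($\aca$) For $\Psi\colon\Inf\to2^\omega$, let $\Psi^*(X)(n)=\Psi(X^{-2n})(n)$. We say that $\Psi$ \emph{settles on $X$} if $\Psi(X^{-i})(n)=\Psi^*(X)(n)$ whenever $i\ge2n$.
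\end{Definition}

If $\Psi$ settles on $X$, then $\Psi^*(X)$ is the pointwise limit of $\Psi(X^{-i})$, and $\Psi^*(X^{-j})=\Psi^*(X)$ for every $j$.

\begin{Lemma}\label{lem:settle}
($\aca$) If $\bar3$ is a $\Delta$-bqo, then every $\Delta$-map $\Psi\colon\Inf\to2^\omega$ settles on some set.
\end{Lemma}
\begin{proof}
Let $m(X)$ be the least $n<X(0)$ with $\Psi(X)(n)\ne\Psi(X^-)(n)$, or $X(0)$ if there is no such $n$. Put
\[
g(X)=2m(X)+\Psi(X^-)(m(X)).
\]
If $m(X)=m(X^-)=n$, then $n\le X(0)<X^-(0)$, and hence $\Psi(X^-)(n)\ne\Psi(X^{-2})(n)$. It follows that $g(X)\ne g(X^-)$ for all $X$. The set $X$ given by Lemma \ref{lem:mono} therefore satisfies $g(X^{-i})\ge i$ for all $i$. For $i\ge2n+2$ we get $m(X^{-i})>n$, so that $\Psi(X^{-i})(n)=\Psi(X^{-(i+1)})(n)$. Thus $\Psi$ settles on $X^{-2}$.
\end{proof}

We shall apply this to a map that approximates a jump hierarchy. Well-foundedness is needed only to make the map total, and for that it is enough to exclude descending sequences of limited growth. This extra generality will matter in the next section.

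\begin{Definition}
($\aca$) For $X\in\Inf$, let $b_X(0)=X(0)$ and $b_X(t+1)=3X(b_X(t))+1$. A sequence of natural numbers is \emph{$X$-bounded} if, for some $j$, it is pointwise at most $b_{X^{-j}}$.
\end{Definition}

The function $b_X$ grows at least exponentially, and $b_X\le b_{X^-}$. If $X(j)\ge b_X(r)$, then induction on $t$ gives $b_X(r+t)\le b_{X^{-j}}(t)$. Hence $t\mapsto b_X(r+t)$ is $X$-bounded for every $r$, and every tail of an $X$-bounded sequence is $X$-bounded.

\begin{Lemma}\label{lem:hier}
($\aca$) Suppose that $\bar3$ is a $\Delta$-bqo. Let $\Lambda$ be a linear order and $G\colon\Inf\to2^\omega$ a $\Delta$-map. For a set $Z$, put $\Lambda_Z=\{\beta\in\Lambda:2\beta\in Z\}$. Assume that, whenever $G(X^{-i})$ converges pointwise to $Z$, the order $\Lambda_Z$ has no $X$-bounded infinite descending sequence. Then there are $X$, $Z$ and $Y$ such that
\begin{enumerate}
\item $G(X^{-i})$ converges pointwise to $Z$;
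\item $Y$ is a jump hierarchy along $\Lambda_Z$ over $Z$;
\item for each $\beta\in\Lambda_Z$, every total function computable from $Z\oplus Y_{<\beta}$ is $X$-bounded.
\end{enumerate}
\end{Lemma}
\begin{proof}
By the recursion theorem we define a possibly partial map $\Psi$, computed from the same oracle as $G$. Write $\Psi^*(X)=Z^X\oplus Y^X$, where $Z^X$ occupies the even positions. We set $\Psi(X)(2n)=G(X)(n)$, so $Z^X$ is always defined. We set
\[
\Psi(X)\bigl(2\langle\beta,\langle e,t\rangle\rangle+1\bigr)=1
\]
if $\beta\in\Lambda_{Z^X}$ and machine $e$ with oracle $Z^X\oplus Y^X_{<\beta}$ halts on $t$ in fewer than $X(0)$ steps. Otherwise this value is $0$. A bit of the oracle is computed only when it is queried.

Call $X$ \emph{regular} if $G(X^{-i})(n)=G(X^{-4n})(n)$ whenever $i\ge4n$. In this case every $X^{-j}$ is regular, and every $Z^{X^{-j}}$ is equal to the limit $Z$ of $G(X^{-i})$.

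We claim that $\Psi(X)$ is total when $X$ is regular. Let the pair $(i,n)$ stand for the computation of $\Psi(X^{-i})(n)$. This computation halts directly unless $n=2\langle\beta,p\rangle+1$ with $\beta\in\Lambda_Z$. In that case, its recursive calls on odd arguments are pairs $(i+2n',n')$ with $n'=2\langle\gamma,p'\rangle+1<X(i)$ and $\gamma<_\Lambda\beta$. So, if a computation diverges, K\H{o}nig's lemma gives an infinite chain of calls $(i_t,n_t)$, and with it a descending sequence $(\beta_t)$ in $\Lambda_Z$. As numbers,
\[
\beta_t\le n_t,\qquad n_{t+1}<X(i_t),\qquad i_{t+1}\le3X(i_t).
\]
Choose $r$ with $i_0,n_0\le b_X(r)$. Then $i_t,n_t\le b_X(r+t)$ for all $t$, so $(\beta_t)$ is $X$-bounded. This contradicts the assumption and proves the claim.

A failure of regularity can be found by a search through the values of $G$. On odd arguments, we run this search in parallel with the computation of $\Psi$, and output $0$ if the search succeeds first. We obtain a total $\Delta$-map that agrees with $\Psi$ on even arguments and on regular sets. By Lemma \ref{lem:settle}, it settles on some $X$. Looking at the even arguments, we see that $X$ is regular. Hence $\Psi$ itself settles on $X$. Put $Z=Z^X$ and $Y=Y^X$. Then (1) holds.

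For every $i$ we have $\Psi^*(X^{-i})=Z\oplus Y$. So for $\beta\in\Lambda_Z$, the value $\Psi(X^{-i})(2\langle\beta,\langle e,t\rangle\rangle+1)$ records whether machine $e$ with oracle $Z\oplus Y_{<\beta}$ halts on $t$ in fewer than $X(i)$ steps. Taking the limit in $i$, we get $Y_\beta=(Z\oplus Y_{<\beta})'$, which is (2).

For (3), let machine $e$ compute a total function $h$ from $Z\oplus Y_{<\beta}$, and put $n_t=2\langle\beta,\langle e,t\rangle\rangle+1$. By (2) we have $\Psi(X^{-2n_t})(n_t)=1$, and so $h(t)<X(2n_t)$. Since $n_t$ is polynomial in $t$, there is $r$ such that $2n_t\le b_X(r+t)$ for all $t$. Then $h(t)\le b_X(r+t+1)$, so $h$ is $X$-bounded.
\end{proof}

A constant map $G$ already gives our first result.

\begin{Theorem}\label{thm:atr}
($\rca$) The following are equivalent:
\begin{enumerate}
\item $\atr$;
\item Nash-Williams' Theorem;
\item the Generalized Higman's Theorem;
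\item the finite sequences over $\bar2$ form a bqo under embeddability;
\item $\bar3$ is a bqo.
\end{enumerate}
\end{Theorem}
\begin{proof}
That (1) implies (3) is the main theorem of \cite{ps}, and (2) follows from (1) and (3) by \cite{marcone-nwt}. Clearly (2) implies (3). Since $\rca$ proves that $\bar2$ is a bqo \cite{marcone-survey}, (3) implies (4). The words $00,01,11$ form an antichain, so (4) implies (5).

Assume (5), which gives $\aca$. Let $\Lambda$ be a well-order and $A$ any set that computes it. Apply Lemma \ref{lem:hier} to the constant map whose value is the join of the domain of $\Lambda$ with $A$. We get a jump hierarchy along $\Lambda$ over a set that computes $A$. Hence (1) holds.
\end{proof}

\section{$\Delta^0_2$-bqo-ness and hyperjumps in $\omega$-models}\label{sec:hj}

Let $(T^A_e)_{e\in\omega}$ be a standard enumeration of the non-empty trees that are primitive recursive in $A$. We take the hyperjump of $A$ to be $\mathcal O^A=\{e:T^A_e\text{ is well-founded}\}$. When it exists, we put
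\[
\Omega^A=\sum_{e\in\mathcal O^A}\KB(T^A_e).
\]
This is a well-order of type $\omega_1^A$. All $\omega$-models below are countable and coded.

\begin{Definition}
The theory $\pio$ is $\aca$ together with the following axiom. For every set $A$ and every non-empty well-order $\alpha$, there is an $\omega$-model $M$ of $\aca$ that contains $A$ and $\alpha$ and satisfies
\begin{quote}
``$\mathcal O^A$ exists, and over every set there is a jump hierarchy along $\omega\cdot\Omega^A\cdot\alpha$''.
\end{quote}
\end{Definition}

Here $\mathcal O^A$ and $\Omega^A$ are computed in $M$, so $\Omega^A$ may well be ill-founded outside $M$. The factor $\omega$ is a convenience: it makes arithmetical recursion along $\Omega^A\cdot\alpha$ directly available in $M$.

\begin{Theorem}\label{thm:lower}
($\aca$) If $\bar3$ is a $\Delta^0_2$-bqo, then $\pio$ holds.
\end{Theorem}
\begin{proof}
Fix $A$ and $\alpha$. Let $L_e=\omega\cdot\KB(T^A_e)$, with the domains made pairwise disjoint, and let
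\[
\Lambda=\Bigl(\sum_{e\in\omega}L_e\Bigr)\cdot\alpha\cdot\omega.
\]
The elements of $\Lambda$ are triples $\langle a,\xi,k\rangle$ with $a\in\bigcup_eL_e$, $\xi\in\alpha$ and $k\in\omega$.

Let $N(X)$ be the set of all $a$ that begin an infinite descending sequence which lies in a single $L_e$ and is pointwise at most $b_X$. By K\H{o}nig's lemma, this condition is $\Pi^0_1$ in $A\oplus X$. Note that $N(X)\subseteq\{0,\dots,X(0)\}$ and $N(X)\subseteq N(X^-)$. Let $D(X)$ consist of those $\langle a,\xi,k\rangle\in\Lambda$ for which the order $L_e$ containing $a$ is disjoint from $N(X)$. Then
\[
G(X)=D(X)\oplus\bigl(N(X)\oplus A\oplus\alpha\bigr)
\]
is a $\Delta^0_2$-map.

For every $X$, the sequence $G(X^{-i})$ converges pointwise to $Z=D\oplus(N\oplus A\oplus\alpha)$, where
\[
N=\bigcup_iN(X^{-i}),\qquad W=\{e:L_e\cap N=\emptyset\},\qquad D=\Bigl(\sum_{e\in W}L_e\Bigr)\cdot\alpha\cdot\omega.
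\]
Since tails of $X$-bounded sequences are $X$-bounded, we have:
\begin{itemize}
\item[(a)] if $e\in W$, then $L_e$ has no $X$-bounded infinite descending sequence;
\item[(b)] if $e\notin W$, then $L_e\cap N$ is non-empty and has no least element.
\end{itemize}
Along an infinite descending sequence in $\Lambda_Z=D$, the coordinates $k$ and $\xi$ and the index $e$ are eventually constant. By (a), no such sequence is $X$-bounded. So Lemma \ref{lem:hier} applies, and we fix $X,Z,Y$ as in its conclusion.

Let $M$ consist of the sets that are computable from $Z\oplus Y_{<\beta}$ for some $\beta\in D$. The order $D$ is non-empty, because $W$ contains the indices of finite trees, and it has no last element. Hence $M$ is an $\omega$-model of $\aca$. It contains $A$, $\alpha$ and $N$, and therefore $W$. All functions in $M$ are $X$-bounded. By (a) and (b), $L_e$ is well-founded in $M$ exactly when $e\in W$. Thus $M$ satisfies $W=\mathcal O^A$, and $D$ is the sum of $\omega$ copies of the order $\omega\cdot\Omega^A\cdot\alpha$ of $M$.

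Finally, let $B\in M$. For some $k$, the set $B$ is computable from the join of $Z$ with the part of $Y$ on the first $k$ copies. The part of $Y$ on the next copy belongs to $M$. Up to a uniformly computable recoding, it is a jump hierarchy along $\omega\cdot\Omega^A\cdot\alpha$ over that join. As this order is well-founded in $M$, there is also such a hierarchy over $B$ in $M$.
\end{proof}

We turn to the converse. In $\pig$, the conclusion of the next Theorem is Freund's \emph{cofinite $\Delta^0_2$-Ramsey theorem} \cite{freund-I}. His proof uses the open Ramsey theorem inside the model, which is not available to us. We replace it with a recursion of known length, bounding the ranks in a way similar to Avigad's proof of the open Ramsey theorem \cite{avigad}.

\begin{Theorem}\label{thm:upper}
($\pio$) For every $k$ and every $\Delta^0_2$-map $F\colon\Inf\to k$, there is $X$ such that $F$ is constant on the cofinite subsets of $X$. In particular, $\bar3$ is a $\Delta^0_2$-bqo.
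\end{Theorem}
\begin{proof}
Write $F(X)=\lim_nf(X\rst n)$ with $f\colon\Fin\to k$. The tree of finite $\sqsubset$-chains along which $f$ changes value at every step is well-founded. Let $\alpha$ be its Kleene--Brouwer order. Let $o(s)\in\alpha$ be the chain consisting of $\emptyset$ and of the initial segments of $s$ at which $f$ changes value. Then
\begin{equation}\label{eq:mind}
s\sqsubset t\text{ and }f(s)\ne f(t)\quad\Longrightarrow\quad o(t)<_\alpha o(s).
\end{equation}
Take a model $M$ for $A=f$ and $\alpha$. The conclusion is arithmetical in $X$, so we may argue in $M$ from now on. We write $\Omega$ for $\Omega^A$.

We first use the hyperjump to decide where $f$ can be kept constant. List $\Fin$ without repetitions as $(s_n)$, with $s_n\subseteq\{0,\dots,n-1\}$. Say that $h\in\Fin$ \emph{respects} a finite set $E$ if $f(s_n\cup t)=f(s_n)$ for all $n\in E$ and $t\subseteq h^{-n}$. Let $T(E,h)$ be the tree of those $t\in\Fin$ that lie above $h$ and are such that $h\cup t$ respects $E$. These trees are uniformly primitive recursive in $A$.

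Using $\mathcal O^A$, we define $E_n\subseteq\{0,\dots,n-1\}$ and $h_n$ of length $n$ so that $T(E_n,h_n)$ is ill-founded. Start with $E_0=h_0=\emptyset$. Put $E_{n+1}=E_n\cup\{n\}$ if $T(E_n\cup\{n\},h_n)$ is ill-founded, and $E_{n+1}=E_n$ otherwise. Then extend $h_n$ by one element so that $T(E_{n+1},h_{n+1})$ is ill-founded. Let $H=\bigcup_nh_n$, and call $s_n$ \emph{quiet} if $n\in E_{n+1}$. We have:
\begin{itemize}
\item[(a)] if $s_n$ is quiet, then $f(s_n\cup t)=f(s_n)$ for all finite $t\subseteq H^{-n}$;
\item[(b)] if $s_n$ is not quiet, then the tree
\[
U_n=\{t\in[H^{-n}]^{<\omega}:f(s_n\cup t')=f(s_n)\text{ for all }t'\subseteq t\}
\]
has a map $\rho_n\colon U_n\to\Omega$ that strictly decreases along $\sqsubset$.
\end{itemize}
Indeed, (a) holds by construction. By (a), the tree $U_n$ in (b) is contained in $T(E_n\cup\{n\},h_n)$, whose Kleene--Brouwer order is a summand of $\Omega$.

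Next, by arithmetical recursion on $\beta\in\Omega\cdot\alpha$, we define infinite sets $H_\beta\subseteq H$ and an increasing sequence of partial functions $v_\beta$ from $\Fin$ to $k$. Let $v_{<\beta}$ be the union of the earlier functions and of the restriction of $f$ to the quiet sets. Choose $H_\beta$ to be almost contained in every earlier $H_\gamma$, and such that for every $s$ the sequence $(v_{<\beta}(s\cup\{x\}))_{x\in H_\beta}$ is eventually constant. Here ``undefined'' counts as an additional value. A diagonal intersection followed by the usual construction of a cohesive set gives such an $H_\beta$ by a fixed arithmetical formula. Let $v_\beta(s)$ be $v_{<\beta}(s)$ if the latter is defined, and the eventual value of the above sequence otherwise. Put $v=\bigcup_\beta v_\beta$.

We show by induction on $\xi\in\alpha$ that, if $o(s)=\xi$, then $v_\beta(s)$ is defined for some $\beta$ in the $\xi$-th copy of $\Omega$. We may assume that $s=s_n$ is not quiet. For $t\in U_n$, let $\beta_t$ be the element $\rho_n(t)$ of the $\xi$-th copy. By a side induction on $\rho_n(t)$ we prove that
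\[
v_{\beta_t}(s\cup t')\text{ is defined for some }t'\subseteq t.
\]
The case $t=\emptyset$ is what we want. Consider any $x\in H^{-n}$ above $t$. There is $t_x\subseteq t\cup\{x\}$ such that $v_{<\beta_t}(s\cup t_x)$ is defined. If $t\cup\{x\}\in U_n$, this follows from the side induction hypothesis. If not, it follows from \eqref{eq:mind} and the main induction hypothesis. If $x\notin t_x$ for some $x$, we are done. Otherwise there is a single $t'\subseteq t$ with $t_x=t'\cup\{x\}$ for infinitely many $x\in H_{\beta_t}$, and then $v_{\beta_t}(s\cup t')$ is defined. This completes both inductions, so $v$ is total.

Let $H_\infty\subseteq H$ be infinite and almost contained in every $H_\beta$. For each $s$, all but finitely many $x\in H_\infty$ satisfy the following:
\begin{itemize}
\item if $s=s_n$ is quiet, then $x\in H^{-n}$;
\item if $s$ is not quiet, then $v(s\cup\{x\})=v(s)$, and $s\cup\{x\}$ is quiet or receives its value at an earlier stage than $s$.
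\end{itemize}
Choose $X\subseteq H_\infty$ so that each $X(j)$ satisfies this for all $s\subseteq X\rst j$. Let $X'$ be a cofinite subset of $X$. Since $\Omega\cdot\alpha$ is well-founded, $X'$ has a shortest quiet initial segment $s$, and $v(s)=v(\emptyset)$. By (a), $F(X')=f(s)=v(s)=v(\emptyset)$.
\end{proof}

We now compare $\pio$ with the theories mentioned in the Introduction. Towsner's $\tlpp$ asserts that, for every ill-founded tree $T$ and well-order $\alpha$, there is a path $p$ such that no path computable from the $\alpha$-th jump of $T\oplus p$ lies to the left of $p$. It implies $\atr$ \cite{towsner}. Freund's $\pig$ asserts, over $\aca$, that every $A$ lies in an $\omega$-model of $\atr+$``$\mathcal O^A$ exists''. Applying this to $A\oplus\alpha$, we see that $\pig$ implies $\pio$.

\begin{Lemma}\label{lem:compare}
The theory $\pio$ proves $\tlpp$ and the consistency of $\tlpp$. The theory $\pig$ proves the consistency of $\pio$.
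\end{Lemma}
\begin{proof}
Let $T$ be a tree with a path $p_0$, and let $\alpha$ be a well-order. Take a model $M$ for $T\oplus p_0$ and $\alpha$. In $M$, the hyperjump computes a leftmost path $p$ of $T$, and the $\alpha$-th jump of $T\oplus p$ exists. So $\pio$ proves $\tlpp$.

For the other claims we use the following facts, provable in $\aca$ \cite[Section VII.2]{simpson}: $\mathcal O^A$ exists if and only if $A$ lies in a coded $\beta$-model, and coded $\beta$-models satisfy $\atr$, hence $\Delta^1_1$-comprehension. We observe that
\begin{equation}\label{eq:beta}
\atr\text{ proves that every coded $\beta$-model $N$ satisfies }\pio.
\end{equation}
Indeed, let $A,\alpha\in N$ be as in the axiom. Then $\alpha$ is a well-order and $\mathcal O^A$ exists. Form a jump hierarchy along $\omega\cdot\Omega^A\cdot\alpha\cdot\omega$ over $\mathcal O^A\oplus A\oplus\alpha$. The sets computable from its levels form a model as required, since $\mathcal O^A$ computes a path through each ill-founded $T^A_e$. The existence of such a model is a $\Sigma^1_1$ statement, so it holds in $N$. Applying \eqref{eq:beta} inside a model provided by $\pig$, we obtain an $\omega$-model of $\pio$, which gives the last claim.

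It remains to find an $\omega$-model of $\tlpp$, assuming $\pio$. We argue in a model for $A=\emptyset$ and $\alpha=1$, where we fix a coded $\beta$-model $N$. If $\mathcal O^\emptyset\in N$, we apply \eqref{eq:beta} inside $N$ and get an $\omega$-model of $\pio$, hence of $\tlpp$. Suppose that $\mathcal O^\emptyset\notin N$, and let $\gamma\in N$ be a well-order. We can compare $\gamma$ with $\Omega^\emptyset$ by recursion along $\Omega^\emptyset$. If $\Omega^\emptyset$ embedded into $\gamma$, then
\[
\mathcal O^\emptyset=\{e:\KB(T^\emptyset_e)\text{ embeds into }\gamma\}
\]
would be $\Delta^1_1$ in $N$, and so would belong to $N$. Thus $\gamma$ embeds into $\Omega^\emptyset$, and every set has a $\gamma$-th jump. Moreover, every ill-founded tree in $N$ has a leftmost path, because its hyperjump exists. So every instance of $\tlpp$ in $N$ has a solution. This is a $\Sigma^1_1$ statement, and hence $N$ satisfies $\tlpp$.
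\end{proof}

\section{From labelled trees to $\Delta^0_2$-bqo-ness}\label{sec:trees}

Montalb\'an \cite{montalban-jullien} proved that, over $\rca$, Fra\"iss\'e's conjecture is equivalent to the statement that $\Tr(\bar2)$, the class of \emph{signed trees}, is a wqo. In this section we show that the latter statement makes $\bar3$ a $\Delta^0_2$-bqo.

\begin{Lemma}\label{lem:tree-to-array}
($\aca$) If $\Tr(Q)$ is a wqo, then $Q$ is a $\Delta^0_2$-bqo.
\end{Lemma}
\begin{proof}
Suppose that $F(X)=\lim_nf(X\rst n)$ is bad, where $f\colon\Fin\to Q$. Let $S_n$ be the tree of all sequences $(s_0,\dots,s_k)$ in $\Fin$ such that
\[
\{n\}=s_0\sqsubset s_1\sqsubset\dots\sqsubset s_k\quad\text{and}\quad f(s_i)\le_Qf(s_{i+1}^-)\text{ for all }i<k.
\]
Its root is $(\{n\})$, and the label of $(s_0,\dots,s_k)$ is $f(s_k)$. An infinite path would give a set $X=\bigcup_is_i$ with $F(X)\le_QF(X^-)$. So $S_n\in\Tr(Q)$.

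By assumption, there are $n<m$ and a homomorphism $\varphi\colon S_n\to S_m$. Let $u_0$ be the root of $S_n$. Given $u_i=(s_0,\dots,s_i)\in S_n$, let $t_i$ be the last entry of $\varphi(u_i)$, and put $s_{i+1}=\{n\}\cup t_i$. Since $\min t_i=m>n$, we have $s_{i+1}^-=t_i$. The condition on labels gives $f(s_i)\le_Qf(s_{i+1}^-)$. Moreover, $s_i\sqsubset s_{i+1}$. This is clear for $i=0$, and for $i>0$ it follows from $\varphi(u_{i-1})\sqsubset\varphi(u_i)$. Hence $u_{i+1}=(s_0,\dots,s_{i+1})$ belongs to $S_n$. We have built an infinite path through $S_n$, a contradiction.
\end{proof}

To pass from two labels to three, we replace each label with a long well-ordered word in two signs. As the label increases, the blocks of one sign get longer and those of the other sign get shorter.

\begin{Lemma}\label{lem:two-three}
($\atr$) If $\Tr(\bar2)$ is a wqo, then so is $\Tr(\bar3)$.
\end{Lemma}
\begin{proof}
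Let $(S_n)$ be a sequence in $\Tr(\bar3)$. The \emph{type} of a node is the pair consisting of its label and the parity of its height, which we code by a number $i\le5$. Fix an infinite well-order $\gamma_0$ and a map $r$ from the nodes of all the $S_n$ to $\gamma_0$ that strictly decreases along $\sqsubset$. Let $\gamma=\gamma_0+2$.

For $i\le5$, let $G_i$ be the well-order with signs $+$ and $-$ that is the sum of $\gamma$ \emph{periods}. Each period consists of a block of $\gamma^{3i}+1$ points with sign $+$, followed by a block of $\gamma^{3(5-i)}+1$ points with sign $-$. Let $P_n$ be the set of pairs $(u,\xi)$ such that $u\in S_n$ and $\xi\in G_i$, where $i$ is the type of $u$. Such a pair has the type of $u$ and the sign of $\xi$. We put
\[
(u',\xi')<(u,\xi)\iff u\sqsubset u'\text{, or }u=u'\text{ and }\xi'<\xi.
\]
This partial order is well-founded. Its finite descending sequences form a signed tree, in which a sequence has the sign of its last entry and the root has sign $+$.

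By assumption, for some $n<m$ there is a homomorphism $\varphi$ from the tree of $P_n$ to that of $P_m$. For $x\in P_n$ and $y\in P_m$, say that $x$ \emph{matches} $y$ if $\varphi$ sends some sequence ending in $x$ to a sequence ending in $y$. Every $x$ matches some $y$, and matched elements have the same sign. Furthermore,
\begin{equation}\label{eq:sim}
\text{if $x$ matches $y$ and $x'<x$, then $x'$ matches some $y'<y$.}
\end{equation}

\emph{Claim.} Let $u\in S_n$ have type $i$, and let $I\subseteq P_m$ be downward-closed. If every $(u,\xi)$ matches an element of $I$, then some $(u,\xi)$ matches an element of $I$ of type $i$.

Suppose that this fails. We write $\xi$ for $(u,\xi)$ and consider only matches in $I$. We first show:
\begin{itemize}
\item[$(+)$] if the last point of a positive block of $G_i$ matches $y$, then some point of that block matches an element $y'\le y$ of type $>i$.
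\end{itemize}
Otherwise, all $y'\le y$ that are matched by points of the block are positive and of type $<i$. In particular $i>0$. Consider any positive element $(v,\eta)$ of type $<i$, where $\eta$ is the $\zeta$-th point of the $d$-th period. Then $\zeta\le\gamma^{3i-3}$, so
\[
w(v,\eta)=\gamma^{3i-1}\cdot r(v)+\gamma^{3i-2}\cdot d+\zeta
\]
defines a strictly increasing map from these elements into $\gamma^{3i}$. By \eqref{eq:sim} and induction on $\zeta$, if the $\zeta$-th point of our block matches $y'\le y$, then $w(y')\ge\zeta$. For $\zeta=\gamma^{3i}$ and $y'=y$ this is impossible. So $(+)$ holds. Exchanging the signs, and replacing each type $j$ with $5-j$, the same argument gives:
\begin{itemize}
\item[$(-)$] if the last point of a negative block of $G_i$ matches $y$, then some point of that block matches an element $y'\le y$ of type $<i$.
\end{itemize}

We now prove by induction on $d$ that, if $\xi$ lies above the whole $d$-th period and matches $(v,\eta)$, then $r(v)>d$. By \eqref{eq:sim} and $(-)$, a negative point of the $d$-th period matches some $(v_1,\eta_1)<(v,\eta)$ of type $<i$. By \eqref{eq:sim} and $(+)$, a positive point of the same period matches some $(v_2,\eta_2)<(v_1,\eta_1)$ of type $>i$. The types differ, so $v\sqsubseteq v_1\sqsubset v_2$. That positive point lies above all earlier periods, so the induction hypothesis gives $r(v_2)\ge d$. Hence $r(v)>d$. Taking $d=\gamma_0$ and $\xi$ in the last period, we reach a contradiction. The Claim is proved.

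Finally, by recursion on the height of $u\in S_n$, we choose an element $y_u=(\psi(u),\eta_u)$ that has the type of $u$ and is matched by some $(u,\xi)$. For the root, we use the Claim with $I=P_m$. For a child $u'$ of $u$, we use it with $I=\{y:y<y_u\}$, which is possible by \eqref{eq:sim}. Then $\psi(u)\sqsubseteq\psi(u')$, and these two nodes are distinct because their types differ. So $\psi$ is a homomorphism from $S_n$ to $S_m$.
\end{proof}

\begin{Corollary}\label{cor:fra-delta}
($\rca$) Fra\"iss\'e's conjecture implies that $\bar3$ is a $\Delta^0_2$-bqo.
\end{Corollary}
\begin{proof}
It implies $\atr$ by \cite{shore,freund-manca}, and it implies that $\Tr(\bar2)$ is a wqo by \cite{montalban-jullien}. Now apply Lemmas \ref{lem:two-three} and \ref{lem:tree-to-array}.
\end{proof}

\section{Labelled scattered orders}\label{sec:laver}

In this section we derive Laver's Theorem from the statement that $\bar3$ is a $\Delta^0_2$-bqo. The first two Lemmas adapt the method of \cite{montalban-fra}. The additional point is that labels which occur only at leaves need only form a bqo in the ordinary sense.

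\begin{Lemma}\label{lem:descent}
($\aca$) Let $(R,\le_R)$ be a qo, and let $\prec$ be a well-founded relation contained in $\le_R$. Every bad continuous $F_0\colon\Inf\to R$ extends to a sequence $(F_n)$ of continuous maps, computed uniformly in $n$, such that
\begin{enumerate}
\item $F_{n+1}(X)=F_n(X)$ or $F_{n+1}(X)\prec F_n(X)$;
\item $F_\infty(X)=\lim_nF_n(X)$ is a bad $\Delta^0_2$-map;
\item if $x\prec F_\infty(X)$, then $x\le_RF_\infty(X^-)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $F_{n+1}(X)$ be the least number $x\le n$ such that $x\prec F_n(X)$ and $x\not\le_RF_n(X^-)$. If there is none, let it be $F_n(X)$. If $F_n$ is bad, then in both cases $F_{n+1}(X)\not\le_RF_n(X^-)$. Since $F_{n+1}(X^-)\le_RF_n(X^-)$, the map $F_{n+1}$ is bad as well. For each $X$ the sequence $F_n(X)$ is eventually constant, because $\prec$ is well-founded. This gives (2). A counterexample to (3) would cause a further change after both $F_n(X)$ and $F_n(X^-)$ have reached their limits.
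\end{proof}

Let $R$ be the set of nodes of a labelled well-founded forest. We count every node among its own descendants. In $\atr$, we define a relation on $R$ by recursion: $t\le t'$ if $t'$ has a descendant $t''$ such that the label of $t$ is at most that of $t''$, and every child of $t$ is $\le$ some child of $t''$. A routine induction shows that this is a qo. By choosing witnesses from the root onwards, we see that $t\le t'$ yields a homomorphism between the trees rooted at $t$ and $t'$.

\begin{Lemma}\label{lem:forest}
($\atr$) Let $R$ be the set of nodes of a well-founded forest labelled by $P\sqcup Q$, in which labels from $Q$ occur only at leaves. If $P\sqcup\bar1$ is a $\Delta^0_2$-bqo and $Q$ is a bqo, then $(R,\le)$ is a bqo.
\end{Lemma}
\begin{proof}
Between each $P$-labelled node $t$ and its children, insert a new node $t^\circ$ labelled by the element of $\bar1$. On the enlarged forest, define $x\le^wy$ by recursion on $x$. It holds if $y$ has a descendant $y'$, called a \emph{witness}, such that the label of $x$ is at most that of $y'$ and every child of $x$ is $\le^wy'$. By induction on $x$, every descendant $x$ of $y$ satisfies $x\le^wy$, and $\le^w$ is transitive.

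For $t,t'\in R$, we show by induction on $t$ that $t\le^wt'$ implies $t\le t'$. Let $t''$ be a witness, which must lie in $R$. If $t$ has its label in $Q$, it is a leaf and we are done. Otherwise $t^\circ\le^wt''$, with a witness $u^\circ$ for some descendant $u$ of $t''$. Each original child $c$ of $t$ then satisfies $c\le^wu^\circ$. The witness for this lies in $R$, so it is a descendant of an original child $c'$ of $t''$. Thus $c\le^wc'$, and $c\le c'$ by the induction hypothesis. Hence $t\le t'$.

Suppose now that $F_0$ is a bad continuous map into $(R,\le)$. It is also bad for $\le^w$. Apply Lemma \ref{lem:descent} to $\le^w$, with the child relation of the enlarged forest as $\prec$. All children of $F_\infty(X)$ are $\le^wF_\infty(X^-)$. Since $F_\infty$ is bad, its labels therefore form a bad $\Delta^0_2$-map into $P\sqcup\bar1\sqcup Q$.

Let $O$ be the open set of those $X$ for which some $F_n(X)$ has its label in $Q$. Such an $F_n(X)$ is a leaf, and so equals $F_\infty(X)$. Take $H$ from the open Ramsey theorem. If $[H]^\omega\subseteq O$, we obtain a bad continuous map into $Q$. Otherwise we obtain a bad $\Delta^0_2$-map into $P\sqcup\bar1$. Both are excluded by the assumptions.
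\end{proof}

\begin{Theorem}\label{thm:laver}
($\atr$) If $\bar3$ is a $\Delta^0_2$-bqo, then Laver's Theorem holds.
\end{Theorem}
\begin{proof}
Let $Q$ be a bqo, and let $(L_n)$ be a sequence of pairwise disjoint $Q$-labelled scattered orders. Hausdorff's analysis of scattered orders is available in $\atr$ \cite{clote}. We apply it to $\sum_nL_n$ and restrict the result to each summand. For each non-empty $L_n$, this gives a well-founded tree whose nodes $\sigma$ carry non-empty convex sets $L_\sigma$. The root carries $L_n$ and the leaves carry singletons. Every other $L_\sigma$ is the sum of the sets at the children of $\sigma$, taken along a finite order, along $\omega$ or along $\omega^*$.

Following Laver \cite{laver}, we split each $L_\sigma$ into a finite list of consecutive convex sets, which we call \emph{pieces}. We do so by arithmetical transfinite recursion. The pieces will be the nodes of a forest $R$ labelled by $\{+,-\}\sqcup Q$. We compute the relation $\le$ on $R$ during the same recursion. This is possible because a comparison of two pieces refers only to comparisons between their proper descendants.

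A singleton is a piece with no children, labelled as its point is. For a finite sum, we concatenate the lists of the summands. For a sum along $\omega$, concatenation gives a sequence of pieces $c_0,c_1,\dots$. Let $k$ be least such that every $c_i$ with $i\ge k$ is $\le$ infinitely many $c_j$, and let $k=0$ if there is no such number. We form the new piece $t=\bigcup_{i\ge k}c_i$, with label $+$ and with the $c_i$ for $i\ge k$ as its children. The list for $L_\sigma$ is $(c_0,\dots,c_{k-1},t)$. Sums along $\omega^*$ are treated symmetrically, with label $-$.

By Lemma \ref{lem:forest} with $P=\bar2$, the qo $R$ is a bqo. In particular, the required $k$ always exists. Otherwise, infinitely many $c_i$ would be below only finitely many $c_j$, and we could extract a bad sequence from them.

By recursion on $t$, we construct an embedding of $t$ into $t'$ for every pair of pieces $t\le t'$. Let $t''\subseteq t'$ be as in the definition of $\le$. If $t$ is a singleton, we map it to $t''$. Otherwise $t$ and $t''$ are sums in the same direction. Each child of $t$ is below some child of $t''$, and hence below infinitely many. So we can assign to the children of $t$, in order, distinct children of $t''$ above them, and take the union of the embeddings already constructed.

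Each $L_n$ is now the sum of a finite, possibly empty, sequence $w_n\in R^{<\omega}$. An embedding of $w_n$ into $w_m$ yields one of $L_n$ into $L_m$. By the theorem of Pakhomov and Sold\`a \cite{ps}, $R^{<\omega}$ is a bqo, and the result follows.
\end{proof}

We can now collect the implications into our main result.

\begin{Theorem}\label{thm:main}
($\rca$) The following are equivalent:
\begin{enumerate}
\item $\pio$;
\item $\bar3$ is a $\Delta^0_2$-bqo;
\item Laver's Theorem: if $Q$ is a bqo, then so is the class of countable $Q$-labelled scattered linear orders;
\item Fra\"iss\'e's conjecture.
\end{enumerate}
\end{Theorem}
\begin{proof}
Statement (2) implies that $\bar3$ is a bqo, and so it implies $\atr$ by Theorem \ref{thm:atr}. Hence (1) and (2) are equivalent by Theorems \ref{thm:lower} and \ref{thm:upper}, and (2) implies (3) by Theorem \ref{thm:laver}. Assume (3), and let $(L_n)$ be a sequence of countable linear orders. If some $L_n$ with $n>0$ is not scattered, then $L_0$ embeds into it. Otherwise we apply (3) with $Q=\bar1$ to $(L_n)_{n>0}$. This gives (4). Finally, (4) implies (2) by Corollary \ref{cor:fra-delta}.
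\end{proof}

\begin{Corollary}\label{cor:strict}
Over $\rca$, Fra\"iss\'e's conjecture implies $\tlpp$ and does not imply $\pig$. It is not provable in $\tlpp$, and in particular it is not provable in $\atr$.
\end{Corollary}
\begin{proof}
Combine Theorem \ref{thm:main} and Lemma \ref{lem:compare} with G\"odel's second incompleteness theorem.
\end{proof}

\section{On trees labelled by an arbitrary bqo}\label{sec:pica}

In the proof of Laver's Theorem, the labels from $Q$ occurred only at leaves. We now show that allowing them at all nodes raises the strength to $\pica$. We turn a graph into a partial order by a construction of Pouzet, which Marcone used in \cite{marcone-found}.

\begin{Lemma}\label{lem:leftmost}
($\atr$) Suppose that $\bar3$ is a $\Delta^0_2$-bqo and that some ill-founded tree $T\subseteq\omega^{<\omega}$ has no leftmost path. Then there is a bqo that is not a $\Delta^0_2$-bqo.
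\end{Lemma}
\begin{proof}
Fix a path $p_0$ through $T$. For sequences $\tau$ and $s$ of the same finite or infinite length, say that $\tau$ is \emph{$s$-small} if $\tau(j)\le\max\{s(j),p_0(j)\}$ for all $j$. A \emph{certificate} is a pair $(s,\sigma)\in\Fin\times T$ with $|s|\ge|\sigma|+2$, such that no $s$-small $\tau\in T$ satisfies $\tau\rst|\sigma|\lex\sigma$. Let $C$ be the set of codes of certificates. We put
\[
(s,\sigma)\to(t,\tau)\iff s^-\sqsubseteq t\text{ and }\sigma\sqsubset\tau.
\]
By recursion on $a$, define $a<_Cb$ to hold if $a<b$ as numbers, $a\not\to b$, and $c<_Cb$ for every $c<_Ca$. This is a strict partial order, and $a\to b$ implies $a\not\le_Cb$. We show that $C\sqcup\omega^2$ is the required qo, where $\omega^2$ is the ordinal.

We first define a bad $\Delta^0_2$-map into it. Let $\ell(X)$ be the leftmost $X$-small path through $T$. The map $\ell$ is $\Delta^0_2$, and $\ell(X^-)$ is equal to $\ell(X)$ or lies to its left. Let $m(X)$ be the least $n<X(0)$ at which these two paths differ, or $X(0)$ if there is none. By K\H{o}nig's lemma, there is a least $k(X)$ such that
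\[
q(X)=\bigl(X\rst k(X),\ \ell(X)\rst m(X)\bigr)
\]
is a certificate. Put
\[
F(X)=\begin{cases}
q(X)\in C&\text{if }m(X)<m(X^-),\\
\omega\cdot m(X^-)+\ell(X^-)(m(X^-))\in\omega^2&\text{otherwise.}
\end{cases}
\]

Suppose that $m(X)<m(X^-)$. Then $\ell(X)\rst m(X)\sqsubset\ell(X^-)\rst m(X^-)$. Since $X\le X^-$ pointwise, the pair $(X\rst k(X^-),\ell(X)\rst m(X))$ is a certificate, and so $k(X)\le k(X^-)$. Thus $q(X)\to q(X^-)$. Suppose instead that both $X$ and $X^-$ fall under the second case. Then $m(X^{-2})\le m(X^-)\le m(X)<X^-(0)$. So $m(X^-)$ is the first position at which $\ell(X^-)$ and $\ell(X^{-2})$ differ, and the latter is smaller there. It follows that $F(X^-)<F(X)$. In the remaining case, $F(X)$ and $F(X^-)$ lie in different parts of the disjoint union. Hence $F$ is bad.

It remains to show that $C$ is a bqo, since then $C\sqcup\omega^2$ is one too. Suppose that $F_0\colon\Inf\to C$ is continuous and bad. Apply Lemma \ref{lem:descent} with $<_C$ as $\prec$. Note that $F_{n+1}(X)\le F_n(X)$ as numbers.

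Let $O$ be the open set of those $X$ such that $F_n(X)>F_n(X^-)$ as numbers for some $n$, and let $n(X)$ be the least such $n$. If $[H]^\omega\subseteq O$, then Lemma \ref{lem:mono} gives $X\subseteq H$ for which $n_i=n(X^{-i})$ is non-decreasing. But then
\[
F_{n_{i+1}}(X^{-(i+1)})\le F_{n_i}(X^{-(i+1)})<F_{n_i}(X^{-i})
\]
for all $i$, which is impossible. By the open Ramsey theorem, we may therefore assume that $O$ is empty. Then $a=F_\infty(X)$ and $b=F_\infty(X^-)$ satisfy $a<b$ as numbers. By Lemma \ref{lem:descent}(3), every $c<_Ca$ satisfies $c<_Cb$. Since $a\not<_Cb$, we conclude that
\[
F_\infty(X)\to F_\infty(X^-)\quad\text{for all }X.
\]

Write $F_\infty(X)=(s_X,\sigma_X)$. Then $p(X)=\bigcup_i\sigma_{X^{-i}}$ is a path through $T$, and sets with a common tail give the same path. We claim that $p(X)(j)\le B(j)$ for all $X$ and $j$, where $B(j)=F_0(\omega^{-(j+1)})$. By continuity, adding a long initial segment of $\omega$ to $X$ ensures that $F_0(X^{-(j+1)})=B(j)$, and it does not change $p(X)$. Now $p(X)(j)$ is an entry of $\sigma_{X^{-(j+1)}}$, so it is at most $F_\infty(X^{-(j+1)})\le B(j)$, as claimed.

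Among the paths bounded by $B$ there is a leftmost one. By the assumption on $T$, some path $p'$ lies to its left. So there is a single $n$ such that $p'\rst n\lex p(X)\rst n$ for all $X$.

Let $\pi(X)(j)=\min s_{X^{-j}}$. By the definition of $\to$, the sequence $\pi(X)$ is strictly increasing and $s_X\sqsubset\pi(X)$. Define a $\Delta^0_2$-map $\Psi$ by
\[
\Psi(X)(j)=1\iff\min s_X\ge\max\{p'(2j),p'(2j+1)\}.
\]
For all $X$ and $j$, we have $\Psi(X^{-i})(j)=1$ when $i$ is large. By Lemma \ref{lem:settle}, there is $X$ with $\Psi(X^{-2j})(j)=1$ for all $j$. Hence $p'\le\pi(X)\le\pi(X^{-n})$ pointwise. Let $(s,\sigma)=F_\infty(X^{-n})$. Then $p'\rst|s|$ is $s$-small. Also $|\sigma|\ge n$, so $p'\rst|\sigma|\lex\sigma$. This contradicts the fact that $(s,\sigma)$ is a certificate.
\end{proof}

\begin{Theorem}\label{thm:pica}
($\atr$) The following are equivalent:
\begin{enumerate}
\item $\pica$;
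\item every bqo is a $\Delta^0_2$-bqo;
\item if $Q$ is a bqo, then $\Tr(Q)$ is a bqo;
\item if $Q$ is a bqo, then $\Tr(Q)$ is a wqo.
\end{enumerate}
\end{Theorem}
\begin{proof}
That (1) implies (2) is due to Montalb\'an \cite{montalban-fra}. If (2) holds and $P$ is a bqo, then $P\sqcup\bar1$ is a $\Delta^0_2$-bqo, so $\Tr(P)$ is a bqo by Lemma \ref{lem:forest} with $Q=\emptyset$. Thus (2) implies (3). Clearly (3) implies (4), and (4) implies (2) by Lemma \ref{lem:tree-to-array}.

Finally, assume (2). Then $\bar3$ is a $\Delta^0_2$-bqo, so by Lemma \ref{lem:leftmost} every ill-founded tree has a leftmost path. This statement is equivalent to $\pica$ \cite{marcone-nwt}.
\end{proof}

\section{Conclusions, remarks, and further work}

\subsection{Other equivalent statements}
Theorem \ref{thm:main} also classifies the statements that Montalb\'an \cite{montalban-jullien} proved equivalent to Fra\"iss\'e's conjecture over $\rca$. One of them says that every countable scattered order is equimorphic to a finite sum of indecomposable ones. Freund's cofinite $\Delta^0_2$-Ramsey theorem for two colours implies that $\bar3$ is a $\Delta^0_2$-bqo \cite{freund-I}. By Theorems \ref{thm:lower} and \ref{thm:upper}, it too is equivalent to $\pio$, and hence to its version for all finite numbers of colours.

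\subsection{Finite orders}
By \cite[Theorem 3.4]{fmps}, for a finite partial order $P$ the statement ``$P$ is a bqo'' is either provable in $\rca$ or implies that $\bar3$ is a bqo. The first case occurs exactly when $P$ is a linear sum of antichains of size at most two. By Theorem \ref{thm:atr}, in every other case the statement is equivalent to $\atr$.

\subsection{Ordinals and ranks}
We have not determined a well-ordering principle equivalent to $\pio$, in the style of the one found for $\pig$ in \cite{fkm}. It would also be interesting to know the least Hausdorff rank at which Fra\"iss\'e's conjecture becomes unprovable in $\atr$. The finite ranks were analysed by Marcone and Montalb\'an \cite{mm}.

\end{document}
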